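\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bx}{\mathbf x}
\newcommand{\bs}{\mathbf s}
\newcommand{\bv}{\mathbf v}
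\newcommand{\sq}{\mathsf q}
\newcommand{\su}{\mathsf u}
\newcommand{\sT}{\mathsf T}
\newcommand{\p}{\mathfrak p}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}

\title{Gross's conjecture: square roots and arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gross predicted that the squares of the Fourier coefficients of certain quaternionic modular forms on $\mathsf G_2$ are central $L$-values of cubic twists of a modular form $f$. We compute the coefficients themselves: they are toric periods of $f$ against cubic characters. This holds for holomorphic cuspidal eigenforms of any level, with trivial central character, on any totally indefinite quaternion algebra over a totally real field. Squaring gives Gross's formula at every level, without absolute values, and without assuming that $f$ is dihedral or that $L(\frac12,f)\neq0$. The main tool is an analogue of the Weil representation on the hypersurface where a quaternary quadratic form equals a cube.
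\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Waldspurger \cite{W81} showed that squares of Fourier coefficients in half-integral weight are central values of quadratic twists of a cusp form $f$. Shintani's formula \cite{Sh} says which square roots occur: they are sums of integrals of $f$ over closed geodesics. Gross conjectured a version of Waldspurger's theorem for $\mathsf G_2$ and cubic twists. Baki\'c--Horawa--Li-Huerta--Sweeting \cite{BHLS} proved it, in absolute value, for dihedral $f$ with $L(\frac12,f)\ne0$.

We prove the corresponding version of Shintani's formula, at any level and over any totally real field. Gross's conjecture follows in the same generality.

\subsection{Fourier coefficients on $\mathsf G_2$}\label{ss:qmf}
Let $F$ be a totally real field and $\psi$ a nontrivial character of $F\backslash\A$. Let $G$ be split of type $\mathsf G_2$, with Heisenberg parabolic $P=MN$. The group $M\cong\GL_2$ acts on the center $Z$ of $N$ by a character $\nu$. The dual $\X$ of $N/Z$ is the space of binary cubic forms, which we write as polynomials $\E=\sum_{i\le3}\E_it^i$. If the discriminant $\Delta=\Delta(\E)$ is nonzero, then $\E$ defines an \'etale cubic algebra $E$. Integral forms define cubic rings \cite{GGS}, and we call $\E$ \emph{maximal} if its ring is $\cO_E$.

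Let $\pi_k$, for $k\geq1$, be the quaternionic (limit of) discrete series of $G(\RR)$. It has no $(N,\psi\circ\E)$-equivariant functional if $\Delta<0$, and a unique one up to scalars if $\Delta>0$ \cite[\S6]{GGS}, \cite{P1}. Pollack \cite{P1} normalizes the resulting Whittaker functions $\cW^\E$ so that
\[
\cW^\E(mg)=\nu(m)^k|\nu(m)|\cW^{\E\circ m}(g).
\]
On the minimal $K$-type, $|\cW^\E(1)|$ is given by $K$-Bessel functions of a multiple of $|\E(i)|$. An automorphic form $\F$ is \emph{quaternionic of weight $(k_v)$} if it corresponds to a vector of the minimal $K$-type of $\bigotimes_{v\mid\infty}\pi_{k_v}$. Its coefficients $a_\E(\F)$ are defined by
\[
\F_\E(g):=\int_{[N]}\F(ng)\psi(-\langle\E,n\rangle)\,dn=a_\E(\F)\prod_{v\mid\infty}\cW^\E(g_v),\qquad g\in G(F_\infty).
\]

\subsection{The conjecture and our results}
Define $V_E$ by $\Ind_E^F1=1\oplus V_E$.

\begin{conj}[Gross \cite{Li}]\label{conj}
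Let $f$ be a cuspidal eigenform of level $1$ and weight $2k$ over $\Q$. It has a lift $\F$ to $G$, of level $1$ and weight $k$, such that $a_\E(\F)^2=L(\frac12,f\otimes V_E)\Delta(\E)^{k-1/2}$ for all totally real maximal $\E$.
\end{conj}

Let $\tau$ be a cuspidal representation of $\PGL_2(\A)$ whose real components are discrete series of weights $2k_v\geq2$. Let $S_\tau$ be the set of finite places where $\tau$ ramifies or $\psi$ has nonzero conductor. At the other finite places $\tau_v=\Ind(\mu_v,\mu_v^{-1})$, with $\mu_v$ unramified and unitary \cite{Bl}. For a finite set $S\supseteq S_\tau$ of finite places, a \emph{lift of $\tau$ outside $S$} is a quaternionic cusp form of weight $(k_v)$ which, at every finite $v\notin S$, is spherical with the Hecke eigenvalues of $\Ind_P^G(\mu_v\circ\nu)$. These are the eigenvalues predicted by Arthur's conjecture. We allow the zero form.

Let $B$ be a totally indefinite quaternion algebra such that $\tau$ transfers to a representation $\tau^B$ of $H=B^\times/F^\times$. Put
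\[
\E(c,d)=t^3-3ct-d,\qquad\text{so that}\qquad\Delta=27(4c^3-d^2).
\]
Every nondegenerate $M(F)$-orbit contains such a form. Let $\cX_{c,d}$ be the set of elements of $F\oplus\sqrt{-3}\,B^{\Trd=0}$ with reduced trace $d$ and reduced norm $c^3$. For $c\Delta\neq0$ this is a homogeneous space for $H$, with stabilizer $K^\times/F^\times$, where $K=F[\sqrt\Delta]$. In \S\ref{ss:cone} we give it a $\mu_3$-torsor on which the adelic stabilizer acts by a character inducing $V_E$. For a genuine function $\Phi$ on the adelic torsor and $f\in\tau^B$, consider the toric period
\[
\cP_{c,d}(\Phi\otimes f)=\int_{[H]}f(g)\sum_{\bx\in\cX_{c,d}(F)}\Phi(g^{-1}\bx)\,dg.
\]
Explicit basic functions $\Phi^0_v$ are given in \eqref{eq:basic} and \eqref{eq:basicreal}. Let $f^0_v$ be the spherical vector or the vector of extreme weight.

\begin{theorem}\label{thm:A}
Let $S$ contain $S_\tau$ and the places dividing $6$. Let $f=f_S\otimes\bigotimes_{v\notin S}f_v^0$ and $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\Phi^0_v$. Here $f_S$ is arbitrary, and $\Phi_S$ is any locally constant genuine function with compact support in $\{c\Delta\neq0\}$. Then there is a lift $\F$ of $\tau$ outside $S$ such that
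\[
a_{\E(c,d)}(\F)=\cP_{c,d}(\Phi\otimes f)
\]
for all $c,d\in F$ with $\Delta$ totally positive.
\end{theorem}

The ring of $\E(c,d)$ need not be maximal. Theorem \ref{thm:lift} gives the coefficients at the other forms $\E$, and for all vectors outside $S$. To state the formula for the squares, put $\epsilon_v(E)=\epsilon(\frac12,\tau_v\otimes V_E)\det V_{E_v}(-1)$.

\begin{theorem}\label{thm:B}
Let $\epsilon=(\epsilon_v)_{v\in S_\tau}$ be signs with product $1$, such that $\epsilon_v=1$ unless $\tau_v$ is square-integrable. There is a lift $\F^\epsilon$ of $\tau$ outside $S_\tau$ whose coefficients are supported on $\X(\cO_F)$ and satisfy, for every totally real maximal $\E$,
\[
a_\E(\F^\epsilon)^2=\begin{cases}L(\half,\tau\otimes V_E)\prod_{v\mid\infty}\Delta(\E)_v^{k_v-1/2}&\text{if }\epsilon_v(E)=\epsilon_v\text{ for all }v\in S_\tau,\\0&\text{otherwise.}\end{cases}
\]
In particular, Conjecture \ref{conj} holds.
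\end{theorem}

The $L$-value vanishes when $\prod_v\epsilon_v(E)=-1$. So the single form $\sum_\epsilon\F^\epsilon$ satisfies Gross's formula for all totally real maximal $\E$.

\begin{remark}
Over $\Q$, the form $\F^\epsilon$ is nonzero if $L(\frac12,\tau)\ne0$: take $E=\Q\times K$ and apply \cite{FH}. If $L(\frac12,\tau)=0$, it is nonzero as soon as one of the displayed $L$-values is, but we do not prove that this always happens. We also do not compute Petersson norms, nor identify the local components at ramified places.
\end{remark}

\subsection{Related work}
The closest earlier result is \cite{BHLS}, which gives $|a_\E|^2$ for maximal $\E$ when $\tau$ is dihedral and $L(\frac12,\tau)\neq0$. It uses a theta lift from $\mathrm{PU}_3$, and it also determines the ramified components. Gan--Gurevich \cite{GG} constructed lifts via $\mathrm{PGSp}_6$ when $L(\frac12,\tau)\ne0$. Algebras of the form $E=\Q\times K$ were treated by Pollack \cite{P2} in weight $12$, and by Kim--Yamauchi \cite{KY} assuming that the lift exists. We use none of these lifts.

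We do borrow several ideas. The Weil representation attached to $\Sym^3$ was linked to the cubic cover of $\SL_2$ by Ginzburg--Rallis--Soudry \cite{GRS} and Mao--Rallis \cite{MR}, the latter using an identity of Duke--Iwaniec \cite{DI}. Lemma \ref{lem:fourier} is a relative of that identity and of Kazhdan's cubic Fourier transform \cite{Ka}. Comparing orbital integrals through a power map follows Flicker \cite{Fl}. Proving automorphy from two parabolic subgroups is the method of the converse theorem and of \cite{Ka}. At almost all places, \eqref{eq:JR} is due to Jiang--Rallis \cite{JR} and Xiong \cite{Xi}.

\subsection{Idea of proof}
Let $Q$ be the other standard maximal parabolic of $G$. We write down a $Q(F)$-invariant series with the desired coefficients. It is automorphic if its Fourier--Jacobi coefficients along $Z$ are automorphic on $\SL_2\subset M$. These coefficients are sums of $\cP_{c,d}$ over $c$ and $d$, so they are integrals of $f$ against a sum over the hypersurface
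\[
\cX:\quad\sq(X)=c^3,
\]
where $\sq$ is a quaternary quadratic form of discriminant $-3$.

We show that this sum behaves like a theta series. Locally, $\SL_2$ acts on $L^2(\cX)$ and commutes with a triple cover of $\SO(\sq)$. Global invariance follows from Poisson summation if $\sq$ is isotropic, and from a comparison with the ordinary theta series of $\sq$ if not. At the places in $S$ we only need invariance under some open subgroup, so ramification causes no difficulty. Waldspurger's toric period formula then yields Theorem \ref{thm:B}.

\subsection*{Outline}
Theta series on $\cX$ are constructed in \S\ref{s:theta}. The main theorems are proved in \S\ref{s:formulas}, granting local results that we establish in \S\ref{s:unram} and \S\ref{s:arch}.

\subsection*{Notation}
From now on $F$ is a totally real field or one of its completions. Put $F'=F[\jmath]$ with $\jmath^2=-3$. It has norm $\Nm$, trace $\tr$ and quadratic character $\omega$. We fix one identification of $\mu_3(\Q(\jmath))$ with $\mu_3\subset\mathbb C$. In the nonarchimedean case $\cO,\p,\varpi,q$ have their usual meanings. Vector spaces carry self-dual measures, and level sets carry Leray measures, indicated by $\delta$. Schwartz spaces are denoted $\Sch$. The sign $\doteq$ means equality up to a nonzero constant independent of the variables. In $\SL_2$ we put $n(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$, $a(t)=\diag(t,t^{-1})$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

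\section{Theta series on a cubic cone}\label{s:theta}
We define $\cX$ and its triple cover in \S\ref{ss:cone} and \S\ref{ss:charts}, and the action of $\SL_2$ in \S\ref{ss:action}. After introducing test functions in \S\ref{ss:schwartz} and their transfers in \S\ref{ss:transfer}, we prove modularity in \S\ref{ss:modular}. In this section $B$ is any quaternion algebra, and $F$ is local unless we say otherwise.

\subsection{The cone and its cover}\label{ss:cone}
Let $\iota$ be the main involution of $B\otimes F'$ and $\sigma$ its Galois conjugation. The space
\[
W=\{X\in B\otimes F':\sigma X=X^\iota\}=F\oplus\jmath B^{\Trd=0}
\]
carries the reduced norm $\sq$, of discriminant $-3$, and the pairing $\langle X,X'\rangle=\Trd(X^\iota X')$. Let $\cX$ be the set of $\bx=(X,c)\in W\times F$ with $\sq(X)=c^3$, and let $\cX^\circ$ be the part where $c\ne0$. Put $t\cdot\bx=(t^3X,t^2c)$ and $d=\Trd X$.

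Let $\widetilde H$ be the pullback of the cubic metaplectic cover of $\SL_3(F')$ along $\Ad:H(F')\to\SL_3(F')$. We use the following standard facts \cite{Ma,KP}.
\begin{itemize}
\item The involution $\sigma$ lifts canonically to $\widetilde H$ and inverts $\mu_3$. Thus $H(F)$ lifts to $\widetilde H$ as the group of $\sigma$-fixed points. Unipotent elements also have canonical lifts.
\item For $B=\mathrm M_2$, the commutator $(a,b)$ of $\diag(a,1)$ and $\diag(b,1)$ is the cubic Hilbert symbol of $F'$ or its inverse. It is trivial on $F^\times\times F^\times$. At finite places the cover is nontrivial on $\SL_2(F')$.
\item Away from $3$ the cover splits over $\PGL_2(\cO_{F'})$, and the adelic cover splits over the rational points. All these lifts are compatible.
\end{itemize}
For $Y\in H(F')$, the cube $\widetilde Y^3$ of a lift does not depend on the lift.

Our $\mu_3$-torsor over $\cX^\circ$ consists of the lifts $\widetilde X\in\widetilde H$ of the image of $X$ in $H(F')$. A \emph{function on $\cX$} always means a genuine function on this torsor, and rational points are given their rational lifts. Modulo scalars, an element of $\SO(W)$ acts by $X\mapsto gX\sigma(g)^{-1}$ for a unique $g\in H(F')$. Let $\cG$ be the resulting triple cover of $\SO(W)$. It contains $H(F)$ and acts on the torsor, and $\mu_3\subset\cG$ acts on functions by a nontrivial character.

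\begin{lemma}\label{lem:chi}
Let $F$ be global, and let $\bx\in\cX_{c,d}(F)$ with $c\Delta\neq0$. The stabilizer $\A_K^\times/\A^\times\subset H(\A)$ acts on the fiber over $\bx$ by a Hecke character $\chi$ with $\Ind_K^F\chi=V_E$.
\end{lemma}
\begin{proof}
The character is the commutator with $X$, so it is automorphic and $\chi^3=1$. At a place split in $K$ we may assume $X=\diag(z,\bar z)$, and then $\chi_v(a)=(a,z/\bar z)$. As $z\bar z=c^3$, this character is trivial exactly when $z$ is a cube. By Cardano's formula, that happens exactly when $\E(c,d)$ splits at $v$. Hence $\chi$ cuts out $EK/K$, by Chebotarev's theorem.
\end{proof}

Suppose that $\bx,\bx'\in\cX^\circ$ and that $u\in F$ satisfies
\[
u^3-3cc'u=\langle X,X'\rangle,\qquad u^2\neq cc'.
\]
Then $Y=(X^\iota X'+cc'u)/(u^2-cc')$ has trace $u$, norm $cc'$ and cube $X^\iota X'$. Given lifts of $\bx$ and $\bx'$, define $\kappa\in\mu_3$ by
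\[
\widetilde X^{-1}\widetilde X'=\kappa\,\widetilde Y^3.
\]
The group $\cG$ acts on both sides by conjugation, so $\kappa$ is $\cG$-invariant.

Any $(X_0,c_0)\in\cX^\circ$ can be made the base point $(1,1)$. Indeed, $\operatorname{Int}(X_0)\circ\sigma$ defines another $F$-form of $B\otimes F'$, and $(X,c)\mapsto(XX_0^{-1},c/c_0)$ identifies the two cones, compatibly with $\cG$ and $\kappa$. When doing this we replace $\psi$ by $\psi(c_0\,\cdot)$. The new algebra is split if and only if $X_0^\perp$ is isotropic.

\subsection{Charts}\label{ss:charts}
If $W$ is isotropic we can therefore arrange that $B=\mathrm M_2$. We call such a choice a \emph{chart}. In a chart,
\[
X=\begin{pmatrix}z&C/\jmath\\ \jmath A&\bar z\end{pmatrix},\qquad\sq(X)=\Nm z-AC,\qquad A,C\in F,\ z\in F'.
\]
The coordinates $A$ of the various charts span the dual of $W$. On $\{A\ne0\}$ we use the coordinates $(c,A,z)$, in which the measure is $|A|^{-1}dc\,dA\,dz$. Let $\su(b)\in H(F')$ be the upper unipotent matrix with entry $b$. Then
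\[
X=\su(z/\jmath A)\,J\,\su(\bar z/\jmath A),\qquad J=\begin{pmatrix}0&-c^3/\jmath A\\ \jmath A&0\end{pmatrix}.
\]
The image of $J$ lies in $H(F)$, so this factorization defines a section $\bs$ of the torsor. We write $\Phi(c,A,z)$ for $\Phi(\bs(\bx))$. For two points put
\[
\zeta=z'/A'-z/A,\qquad\text{so that}\qquad\Nm\zeta=\sq(X'/A'-X/A).
\]

\begin{lemma}\label{lem:kappa}
Trivialize the torsor by $\bs$.
\begin{enumerate}
\item If $\Nm\zeta\neq0$, then $\kappa=(\zeta,A/A')$.
\item On any set where $c,z,A,A^{-1}$ are bounded, $\bs$ is equivariant for a neighborhood of $1$ in $\cG$.
\item The function $\kappa$ is constant near any pair with $AA'\ne0$ and $(c,c')\neq(0,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $\bs(\bx)^{-1}\bs(\bx')$ is conjugate to
\[
(J^{-1}\su(\zeta/\jmath)J)\cdot(J^{-1}J')\cdot\su(\bar\zeta/\jmath),
\]
and $J^{-1}J'=\diag(\alpha,1)$ with $\alpha=(A'/A)^2(c/c')^3$. Conjugation by $\diag(\jmath\zeta,1)$ moves the outer factors into $H(F)$, and multiplies the middle one by $(\jmath\zeta,\alpha)=(\zeta,A/A')$. The same conjugations move $X^\iota X'$, and hence $Y$, into $\GL_2(F)$, over which the cover is split.

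(2) We may assume that $F$ is nonarchimedean. For $g_1,g_2$ near $1$, apply the Iwahori factorization to $g_1Jg_2$. Moving a lower unipotent across $J$ makes it upper unipotent and multiplies its entry by the bounded number $c^3/3A^2$. So $g_1Jg_2=\su(b_1)t_1Jt_2\su(b_2)$ in $\widetilde H$, with $t_1,t_2$ diagonal and uniformly close to $1$. Such $t_i$ are cubes, so they contribute no root of unity.

(3) If $\Nm\zeta\ne0$, use (1). If $X$ and $X'$ are proportional, then $A/A'$ is a cube. Otherwise a small element of $\cG$ makes $\Nm\zeta$ nonzero, and we use (2).
\end{proof}

\subsection{The action of $\SL_2$}\label{ss:action}
Let $R=F[\theta]/(\theta^3-m)$ with $m\in F^\times$, and let $N_R$ be its norm. By Kummer theory, the character $\chi=(m,\cdot)$ of $F'^\times$ induces $V_R$.

\begin{lemma}\label{lem:fourier}
For $b\in F^\times$ and $f\in\Sch(R\times F')$,
\[
\int_{F'}\!\int_R\widehat f(r,\xi)\chi(\xi)\psi\Big(\frac{N_Rr}{b\Nm\xi}\Big)\frac{dr\,d\xi}{|\Nm\xi|}
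=|b|\int f(\rho,\zeta)\chi(\zeta)^{-1}\delta(bN_R\rho+\Nm\zeta)\,d\rho\,d\zeta.
\]
\end{lemma}
\begin{proof}
The pushforward of a Schwartz function under either norm has at worst a logarithmic singularity, so it lies in $L^1\cap L^2$. Thus both sides converge by Cauchy--Schwarz and are continuous, and we may take $f=f_1\otimes f_2$. Let $g_1,g_2,G_1,G_2$ be the pushforwards of $f_1,\chi^{-1}f_2,\widehat f_1,\chi\widehat f_2$. The claim is that
\[
\int\widehat G_1(1/bn)G_2(n)|n|^{-1}dn=|b|\int g_1(t)g_2(-bt)\,dt.
\]
For a unitary character $\lambda$ put $g[\lambda]=\int g(t)\lambda(t)|t|^{-1/2}dt$. By Plancherel's theorem on $F^\times$, the right side is $|b|^{1/2}\int\lambda(-b)^{-1}g_1[\lambda^{-1}]g_2[\lambda]\,d\lambda$. By Tate's functional equations for $F$, $F'$ and $R$, the left side is the same integral with the extra factor
\[
\lambda(-1)\,\gamma_F(\lambda)\,\gamma_{F'}(\chi^{-1}\cdot\lambda\circ\Nm)\,\gamma_R(\lambda^{-1}\circ N_R),
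\]
where the gamma factors are taken at $\frac12$. By inductivity, the product of the first two gamma factors is a constant times $\gamma_R(\lambda\circ N_R)$. Taking $\lambda=1$ shows that the constant is $\gamma_{F'}(\chi^{-1})$, which is $\chi(\jmath)^{-1}=1$ by \cite{FQ}. Since $\gamma_R(\lambda\circ N_R)\gamma_R(\lambda^{-1}\circ N_R)=\lambda(-1)$, the extra factor is $1$.
\end{proof}

The metaplectic double cover of $\mathrm{Sp}_4$ splits over $\Sym^3(\SL_2)$ \cite{GRS}. The resulting Weil representation $\Omega_\psi$ on $L^2(F^2)$ is
\begin{equation}\label{eq:weil}
\begin{split}
n(t)\phi(x,y)&=\psi(3tx^2+3t^2xy+t^3y^2)\,\phi(x+ty,y),\\
a(t)\phi(x,y)&=\omega(t)|t|^2\phi(tx,t^3y),\\
w\phi(x',y')&=\gamma\,|3|^{1/2}\int\phi(x,y)\psi(-3xx'-yy')\,dx\,dy.
\end{split}
\end{equation}
The character $\omega$ and the Weil index $\gamma$ come from the Gaussian integral of $3x^2+3xy+y^2$, which is the norm form of $F'$. Note that $n(t)$ acts on $\psi(x^3/y)\phi(x,y)$ simply by $x\mapsto x+ty$.

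Fix a chart. For $\Phi\in L^2(\cX)$ and $\xi\in F'^\times$, put
\begin{equation}\label{eq:phixi}
\phi_\xi(x,A)=\frac{(A,\xi)|3|^{1/2}}{|A|^2}\psi\Big(\frac{-x^3}{A\Nm\xi}\Big)\int\Phi(c,A,z)\psi\Big(\frac{3cx+\tr\xi z}A\Big)dc\,dz.
\end{equation}
This is a unitary map onto $L^2(F'\times F^2)$. Let $\SL_2$ act on $L^2(\cX)$ by acting on each $\phi_\xi$ through $\Omega_{\psi(\cdot/\Nm\xi)}$. Let $\cD$ be the sum over all charts of the spaces $C_c^\infty(F\times F^\times\times F')$, and put
\[
\cR\Phi(\bx',u)=\int_\cX\kappa\,\Phi(\bx)\,\delta(u^3-3cc'u-\langle X,X'\rangle)\,d\bx.
\]

\begin{theorem}\label{thm:local}
This action commutes with $\cG$ and does not depend on the chart. We have $n(t)\Phi=\psi(3ct)\Phi$ and $a(t)\Phi(\bx)=\omega(t)|t|^4\Phi(t\cdot\bx)$. For $\Phi\in\cD$ we have, in the measures of any chart and almost everywhere,
\begin{equation}\label{eq:kernel}
w\Phi(t\cdot\bx')=\gamma\,|3|\,|t|^{-2}\int_F\cR\Phi(\bx',u)\psi(3tu)\,du.
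\end{equation}
\end{theorem}
\begin{proof}
The formulas for $n(t)$ and $a(t)$ are immediate. By homogeneity we may take $t=1$ in \eqref{eq:kernel}. Take $m=A/A'$, so that
\[
x^3/A-x'^3/A'+AA'+3xx'=A^{-1}N_R(x-x'\theta+A'\theta^2).
\]
By \eqref{eq:weil} and \eqref{eq:phixi}, the distribution kernel of $w$ on $AA'\ne0$ is
\[
\frac{\gamma|3|^{3/2}}{|AA'|}\int\chi(\xi)\psi\Big(-\frac{N_R(x-x'\theta+A'\theta^2)}{A\Nm\xi}+\frac{3cx}A-\frac{3c'x'}{A'}-\tr\xi\zeta\Big)\frac{dx\,dx'\,d\xi}{|\Nm\xi|}.
\]
This is the Fourier transform of Lemma \ref{lem:fourier}, with $b=-A$, in all variables except the coefficient of $\theta^2$. We compute it by applying the lemma and inverting the transform in that variable. This is legitimate because, for fixed $A'$, the substitution $A=A_0p^3$, $x=px_0$ turns the cubic into
\[
A_0^{-1}N_R(x_0-x'\theta_0+pA'\theta_0^2),\qquad\theta_0^3=A_0/A'.
\]
So integration against a test function in $A$ supplies the missing variable, and the lemma is applied to a Schwartz function.

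The dual variable is $\rho=c/A+(c'/A')\theta^{-1}-(u/A')\theta^{-2}$, and the inversion contributes $|3/A'|\psi(3u)\,du$. The self-dual measure of $R$ is $|27m^2|^{1/2}$ times the coordinate measure, and
\begin{equation}\label{eq:normzeta}
\Nm\zeta-AN_R\rho=(u^3-3cc'u-\langle X,X'\rangle)/AA'.
\end{equation}
Finally $\chi(\zeta)^{-1}=\kappa$ by Lemma \ref{lem:kappa}. This proves \eqref{eq:kernel} for $\Phi$ compactly supported in our chart.

The kernel in \eqref{eq:kernel} is $\cG$-invariant. So $g\in\cG$ commutes with $w$ on those $\Phi$ for which $\Phi$ and $g\Phi$ are both compactly supported in $\{cA\ne0\}$, and these are dense. Two charts give the same operators $n(t)$ and proportional operators $w$. They therefore agree on both unipotent subgroups, which generate $\SL_2$.
\end{proof}

\subsection{Test functions}\label{ss:schwartz}
If $W$ is isotropic, let $\cS$ be the span of the $\SL_2$-translates of the $\SL_2$-smooth vectors in $\cD$. Its elements are $\cG$-smooth, by Lemma \ref{lem:kappa}(2). The diagonal torus of $\cG$ has open orbits on the variable $\xi$, so $\phi_\xi\in L^2(F^2)$ is defined for every $\xi\in F'^\times$. If $W$ is anisotropic, put $\cS=C_c^\infty(\cX^\circ)$.

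\begin{lemma}\label{lem:schwartz}
Let $W$ be isotropic. Then $C_c^\infty(\cX^\circ)\subset\cS$. For $\Phi\in\cS$, every $\phi_\xi$ is a Schwartz function, and
\begin{equation}\label{eq:bound}
|\Phi(\bx)|\leq|c|^{-1/2}\|X\|^{-1}\Phi^+(X)\quad\text{for some }\Phi^+\in\Sch(W).
\end{equation}
\end{lemma}
\begin{proof}
First let $F$ be nonarchimedean. Take $\Phi\in C_c^\infty(\cX^\circ)$, and let $\bx'$ range over a compact subset of $\cX-\{0\}$. Scaling $\bx$ shows that $\cR\Phi(\bx',u)$ is invariant under $u\mapsto tu$ for $t$ near $1$. It is also constant for $u$ near $0$, uniformly in $\bx'$, because there its defining equation is submersive in $\bx$ and Lemma \ref{lem:kappa}(3) applies. By \eqref{eq:kernel}, $w\Phi$ has bounded support. Thus $\Phi$ and $w\Phi$ are fixed by $n(t)$ for small $t$, so $\Phi$ is smooth.

Now let $\Phi\in\cD$ be smooth. Then $\phi_\xi=0$ for large $\xi$. Multiplication by $\psi(tA)$ fixes $\Phi$ for small $t$. It acts on $\phi_\xi$ as the element $t\Nm(\xi)e$ of the Heisenberg group, for a fixed extreme weight vector $e\in\Sym^3$. The translates of $e$ by any open subgroup of $\SL_2$ span $\Sym^3$. So $\phi_\xi$ is fixed by $\Nm(\xi)\Lambda$ for a small lattice $\Lambda$ independent of $\xi$; the central character $\psi(\cdot/\Nm\xi)$ does not interfere, as $\xi$ is bounded. Hence $\phi_\xi$ is Schwartz, and $A$ is bounded on the support of $h\Phi$ for each $h\in\SL_2$. This holds in every chart, so $h\Phi$ has bounded support.

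Next let $F=\RR$, and rescale so that $\psi(x)=e^{ix}$. On the function $\psi(s^3y^2/\Nm\xi)\phi_\xi(sy,y)$, the standard basis of $\mathfrak{sl}_2$ acts by
\begin{equation}\label{eq:lie}
\partial_s,\qquad3y\partial_y+2-2s\partial_s,\qquad s(3y\partial_y+2)-s^2\partial_s+\frac{i\Nm\xi}{3y^2}\partial_s^2.
\end{equation}
These are polynomial in $s$ and $\xi$, so they act on $\Phi$ by differential operators. Thus $\cD$ is stable under $\mathfrak{sl}_2$ and consists of smooth vectors. Each operator $h^{-1}Ah$ is a combination of iterated commutators of $A$ with \eqref{eq:lie}, so it preserves $\cD$. These operators span $\Sym^3$, so $\phi_\xi$ is Schwartz. It also follows that $\cS$ is stable under multiplication by polynomials on $W$.

In both cases, a fixed neighborhood of $1$ in $\cG\times F^\times$ moves $\bx$ over a set of measure $\gg|c|\,\|X\|^2$. Smoothness and square-integrability now give \eqref{eq:bound}, using Sobolev's inequality when $F=\RR$.
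\end{proof}

\subsection{Transfer along the cube map}\label{ss:transfer}
For $Y\in W$ write $u=\Trd Y$ and $c=\sq(Y)$, so that $Y^3=(u^2-c)Y-cu$. Put
\[
\Phi^*(Y)=|u^2-c|\,\Phi(\widetilde Y^3,c).
\]
We call $\Phi'\in\Sch(W)$ a \emph{transfer} of $\Phi$ if $\Phi'$ and $\Phi^*$ have the same integral $O(c,u)$ over each level set with $c(u^2-c)(u^2-4c)\neq0$. Let $\SL_2$ act on $\Sch(W)$ by the usual Weil representation for $\psi(3\sq)$.

\begin{prop}\label{prop:transfer}
Every $\Phi\in\cS$ has a transfer $\Phi'$, and $\Phi'=\Phi^*$ on $F^\times$. If $W$ is anisotropic, we may take $\Phi'=\Phi^*$. If $W$ is isotropic, then $h\Phi'$ is a transfer of $h\Phi$ for all $h\in\SL_2$. In the setting of \S\ref{ss:basic}, $1_{W(\cO)}$ is a transfer of $\Phi^0$.
\end{prop}
\begin{proof}
The function $\Phi^*$ is smooth near $F^\times$, and orbital integrals determine values at scalars. So any transfer equals $\Phi^*$ there. For $Y=u/2+\jmath Y_0$ we have $u^2-c=3\operatorname{Nrd}(u/2+Y_0)$, which is anisotropic if $B$ is a division algebra. This settles the case of anisotropic $W$.

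Let $W$ be isotropic. The part of $\cX_{c,d}$ where $\|X\|\leq r$ has measure $O(r)$, and $\|X\|\gg|c|^{3/2}$. So \eqref{eq:bound} shows that $\Phi^*$ is integrable, locally uniformly as $\Phi$ is moved by $\cG\times F^\times$. By duality and continuity, \eqref{eq:kernel} then holds for all $\Phi\in\cS$ at $\bx'=(1,1)$. It reads
\[
|t|^2(wn(b)\Phi)(t^3,t^2)\doteq\int O(c,u)\psi(3bc+3tu)\,dc\,du.
\]
The same formula computes $(wn(b)\Phi')(t)$ from the orbital integrals of $\Phi'$. Hence there is a constant $C_0$ such that $\Phi'$ is a transfer of $\Phi$ if and only if
\begin{equation}\label{eq:line}
|t|^2(h\Phi)(t^3,t^2)=C_0\,(h\Phi')(t)\qquad(t\in F^\times)
\end{equation}
for all $h=wn(b)$. The two sides transform alike under the Borel subgroup and are continuous in $h$. So \eqref{eq:line} then holds for all $h$, which proves equivariance. In the setting of \S\ref{ss:basic} we have $C_0=1$, and both functions are $\SL_2(\cO)$-fixed by Proposition \ref{prop:basic}. It thus suffices to check \eqref{eq:line} at $h=1$, where both sides are $1_\cO(t)$.

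It remains to find a transfer of $\Phi\in\cD$. By Lemma \ref{lem:kappa}, $\Phi(\widetilde Y^3,c)$ is the restriction of a smooth function of $(Y^3,c,u)$ with compact support in $Y^3\neq0$. Use a partition of unity. On a piece where $u^2\neq c$, the function $\Phi^*$ lies in $C_c^\infty(W)$. Other pieces matter only if $B$ is split. In that case every function in $C_c^\infty(F^2)$ is an orbital integral, because $Y\mapsto(c,u)$ is a surjective submersion on nonscalar $Y$. So we need only see that $O$ is smooth. This is clear on a piece where $Y^3$ is nonscalar. The remaining pieces lie near $u^2=c\neq0$. There $Y_0$ is split regular semisimple, and a split orbital integral is a smooth function of the eigenvalue.
\end{proof}

\subsection{Modularity}\label{ss:modular}
Let $F$ be global, and let $S$ be a nonempty finite set of finite places outside which $B$ is split. For $\Phi\in\bigotimes'_v\cS_v$, restricted with respect to the $\Phi_v^0$, put
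\[
\Theta(\Phi)(g)=\sum_{\bx\in\cX^\circ(F)}\Phi(g^{-1}\bx),\qquad g\in\cG(\A).
\]
By \eqref{eq:bound}, \eqref{eq:basic} and the product formula for $c$, this sum is dominated by an ordinary theta series.

\begin{theorem}\label{thm:modular}
Let $\Phi_S\in C_c^\infty(\cX^\circ(F_S))$. If $\gamma\in\SL_2(F)$ is close enough to $1$ at $S$, then $\Theta(\Phi_S\otimes\gamma\Phi^S)=\Theta(\Phi_S\otimes\Phi^S)$ for all $\Phi^S\in\bigotimes'_{v\notin S}\cS_v$.
\end{theorem}
\begin{proof}
We may assume that $\Phi_S$ is factorizable, and that $\gamma$ fixes $\Phi_v$ at each $v\in S$ where $W$ is isotropic. Let $D$ be the difference of the two sides.

\emph{Isotropic $W$.} We may assume that $\Phi_S$ is supported in $\{A\ne0\}$ for a rational chart. Take $g\in\cG(\A^S)$ and a nonconstant Fourier coefficient of $\Theta(\Phi)$ along $\su$ at $g$. By unfolding in $z$ and Poisson summation in $c$, it equals
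\[
\sum_{(x,A)\in F^2}\phi_\xi(x,A)
\]
for some $\xi\in F'^\times$, where $\phi_\xi$ is formed from $g\Phi$. The terms with $c=0$ or $A=0$ vanish because of $\Phi_S$. Moreover $\phi_\xi\in\Sch(\A^2)$, by Lemma \ref{lem:schwartz} and Proposition \ref{prop:basic}. So this sum is a theta series, and it is $\SL_2(F)$-invariant.

Thus the restriction of $D$ to $\cG(\A^S)$ is left invariant under $\su(F'_v)$ for finite $v\notin S$. It is also left invariant under rational lower unipotents close to $1$ at $S$. The group $\su(F_v')$ and its conjugate by such an element generate a group containing $\mu_3$. Hence $D=0$ on $\cG(\A^S)$, and then everywhere by weak approximation.

\emph{Anisotropic $W$.} Now $[\cG]$ is compact, and $D$ is itself a sum over $\cX^\circ(F)$. Unfold one factor in $\int|D|^2$. We see that it suffices to prove $\int_{[H_0]}D(hg)\,dh=0$ for every $g$ and the stabilizer $H_0$ of every rational point. Make that point the base point, so that $H_0=H$, and let $\Phi'=\bigotimes\Phi'_v$ be a transfer of $g\Phi$. We claim that
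\begin{equation}\label{eq:compare}
\int_{[H]}\Theta(\Phi)(hg)\,dh=\int_{[H]}\sum_{Y\in W(F)}\Phi'(h^{-1}Y)\,dh.
\end{equation}
By Lemma \ref{lem:chi}, a nonscalar orbit $\cX_{c,d}(F)$ contributes only if $\E(c,d)$ has a root $u\in F$. The root is unique, because $K\subset B$ is a field. So the contributing orbits are exactly the cubes of the nonzero orbits in $W(F)$. Their contributions agree, by Proposition \ref{prop:transfer} and the product formula for $u^2-c$. Finally $\Phi'(0)=0$, since $\Phi'_v=\Phi^*_v$ at an anisotropic place. This proves \eqref{eq:compare}.

At an anisotropic place, $\Phi_v^*$ depends only on $g_v$ and on the line through the base point, both of which range over compact sets. So up to scalars and isometries only finitely many $\Phi^*_v$ occur, and we may assume that $\gamma$ fixes them all. By Proposition \ref{prop:transfer}, replacing $\Phi^S$ by $\gamma\Phi^S$ then replaces $\Phi'$ by $\gamma\Phi'$. This does not change the right side of \eqref{eq:compare}.
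\end{proof}

\section{The lift and its Fourier coefficients}\label{s:formulas}
In \S\ref{ss:toric} and \S\ref{ss:jacquet} we show that toric functionals on $H$ and Jacquet integrals on $G$ are governed by the same integral transform. We list the remaining local results in \S\ref{ss:localresults}. We then square the periods in \S\ref{ss:squares}, construct the lift in \S\ref{ss:lift}, and prove the main theorems in \S\ref{ss:proofs}.

Until \S\ref{ss:squares}, $F$ is local and $B=\mathrm M_2$. If $F$ is nonarchimedean, then $\psi$ has conductor $0$, the character $\mu$ is unramified and unitary, and $\tau=\Ind(\mu,\mu^{-1})$. If $F=\RR$, then $\mu=\sgn^k|\cdot|^{k-1/2}$ and $\tau\subset\Ind(\mu,\mu^{-1})$ is the discrete series.

Given $\phi\in L^2(F^2)$, we write $\sT\phi$ for a distribution in $(c,d)$ whose Fourier transform in $d$ is the function
\begin{equation}\label{eq:T}
\int\sT\phi(c,d)\psi(d/y)\,dd=\mu(y)|y|^{3/2}\int\phi(sy,y)\psi(s^3y^2-3cs)\,ds.
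\end{equation}
The group $\SL_2$ acts on $\phi$ through $\Omega_\psi$.

\subsection{Toric functionals}\label{ss:toric}
For $\Phi\in\cS$ and $f\in\tau$, put
\[
\cM_0\Phi(c,d)=\int_{\cX_{c,d}}\Phi(\bs(\bx))\mu(A)|A|^{-1/2}d\bx,\qquad
\cM(\Phi\otimes f)=\int_{\mathbb P^1}f(g)\cM_0(g\Phi)\,dg.
\]
The second integral makes sense because $g\mapsto\cM_0(g\Phi)$ lies in $\Ind(\mu^{-1},\mu)$. For $c\Delta\ne0$, the $H$-invariant functionals on $C_c^\infty(\cX_{c,d})\otimes\tau$ form a space of dimension at most one \cite{W85}. This space is spanned by $\cM(\cdot)(c,d)$. That is clear for principal series, and for $F=\RR$ it follows from \S\ref{ss:realvector}.

\begin{prop}\label{prop:M}
There is an $\SL_2$-equivariant map $\Phi\otimes f\mapsto\phi_{\Phi,f}$ from $\cS\otimes\tau$ to the smooth vectors of $L^2(F^2)$ such that $\cM(\Phi\otimes f)=\sT\phi_{\Phi,f}$ on $c\neq0$.
\end{prop}
\begin{proof}
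It suffices to treat $\cM_0$. Since $d=\tr z$, substituting $A=ty$ and using \eqref{eq:phixi} gives $\cM_0\Phi\doteq\sT\phi$, where
\begin{equation}\label{eq:mellin}
\phi(x,y)=\int_{F^\times}\mu(t)|t|^{1/2}\phi_t(tx,ty)\,dt.
\end{equation}
Each map $\Phi\mapsto\phi_t(t\,\cdot)$ is equivariant for $\Omega_\psi$. So we need only show that \eqref{eq:mellin} converges in $L^2$. The norm $\|\phi_t\|$ is $\SL_2$-invariant and decays rapidly as $t\to\infty$. It is therefore enough to prove that $\|\phi_t\|\ll|t|^{-1/4}$ for $\Phi\in\cD$.

Using a Fej\'er kernel, we have
\[
\int_{\|\xi\|\leq r}\|\phi_\xi\|^2d\xi\ll r^2\int_{\|b\|\ll1/r}|\langle\su(b)\Phi,\Phi\rangle|\,db.
\]
For a given $\bx$, the set of $b$ with $\su(b)\bx$ in a fixed bounded set has measure $\ll|A|^{-1-\varepsilon}$. Also $|A|^{-\lambda}$ is locally integrable on $\cX$ for $\lambda<1$. So the right side is $\ll\int|\Phi|\min(1,r^2|A|^{-1-\varepsilon})\ll r^{3/2}$. Smoothness under the diagonal torus of $\cG$ turns this into the desired pointwise bound.
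\end{proof}

\subsection{Jacquet integrals}\label{ss:jacquet}
Let $\alpha$ and $\beta$ be the short and long simple roots. Choose a Chevalley basis with vectors $e_i$ for $i\alpha+\beta$ and $e_Z$ for $3\alpha+2\beta$, such that
\[
[e_\alpha,e_i]=-(i+1)e_{i+1}\ \ (i\le2),\qquad[e_0,e_3]=e_Z,\qquad[e_1,e_2]=-3e_Z.
\]
Put $\langle\E,\sum v_ie_i\rangle=\sum\E_iv_i$. We identify $\SL_2$ with the derived group of $M$, so that $n(t)=x_\alpha(t)$. In the $\SL_2$ of the root $\beta$, put $h_\beta(t)=\diag(t,t^{-1})$ and $w_\beta=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

Realize $I(\mu)=\Ind_P^G(\mu\circ\nu)$ on the smooth functions satisfying
\[
\varphi(m\bar ng)=\mu(\nu(m))^{-1}|\nu(m)|^{-3/2}\varphi(g),
\]
where $\bar n$ lies in the opposite radical. Put $\pi=I(\mu)$ if $F$ is nonarchimedean, and $\pi=\pi_k\subset I(\mu)$ if $F=\RR$ \cite[\S6]{GGS}. Let $e_-$ be a lowest root vector. On $N$ we have $|\varphi(n)|\ll\|\Ad(n^{-1})e_-\|^{-3/2}$. So $\varphi|_N\in L^2(N)$, and $\varphi_Z(n)=\int_Z\varphi(nz)\,dz$ is bounded.

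The Fourier transform of $\varphi_Z$ is a tempered distribution on $\X$. Since $\varphi$ is $M$-smooth, it is a smooth function on the open $M$-orbits. Its value $\lambda_\E(\varphi)$ at $\E$ is the Jacquet integral. This is a continuous $(N,\psi\circ\E)$-equivariant functional, and
\begin{equation}\label{eq:equiv}
\lambda_\E(m\varphi)=\mu(\nu(m))^{-1}|\nu(m)|^{3/2}\lambda_{\E\circ m}(\varphi),\qquad\Delta(\E\circ m)=\nu(m)^2\Delta(\E).
\end{equation}

Let $N\rtimes\SL_2$ act on $\Sch(Fe_0+Fe_1)$ by the Schr\"odinger--Weil representation with central character $\psi$. For $\eta$ in this space, put $\varphi_\eta=\int\overline{\eta(v)}\exp(v)\varphi\,dv$.

\begin{prop}\label{prop:FJ}
There is an $\SL_2$-equivariant map $(\varphi,\eta)\mapsto\phi_{\varphi,\eta}\in L^2(F^2)$ such that $\lambda_{\E(c,d)}(w_\beta\varphi_\eta)=\sT\phi_{\varphi,\eta}(c,d)$ on $\Delta\ne0$.
\end{prop}
\begin{proof}
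We compute with tempered distributions. The Borel subgroup of $M$ moves $(\E_3,\E_2)$ submersively where $\E_3\neq0$, so smoothness lets us specialize these variables to $(1,0)$. Put
\[
\varphi^\flat(n)=\int\varphi\big(n\exp(v_2e_2+v_3e_3+ze_Z)\big)\psi(-z)\,dv_2\,dv_3\,dz
\]
and $\phi(x,y)=\varphi^\flat(\exp(ye_0+xe_1))$. With $y=-1/r$ we have
\[
x_\beta(r)w_\beta x_\alpha(s)=x_{-\beta}(1/r)\,h_\beta(r)\,x_\alpha(s)\exp\Big(y\sum_is^ie_i\Big),
\]
and the commutation relations give
\begin{equation}\label{eq:cone}
\varphi^\flat\Big(\exp\Big(y\sum_is^ie_i\Big)\Big)=\psi(s^3y^2)\,\phi(sy,y).
\end{equation}
Now $\Ad(w_\beta^{-1})$ sends $e_1,e_2,e_3,e_Z$ to $-e_\alpha,e_2,e_Z,-e_3$. Moving $w_\beta$ to the left in the Jacquet integral therefore gives
\[
\lambda_{\E(c,d)}(w_\beta\varphi)=\int\mu(-y)|y|^{3/2}\phi(sy,y)\psi(s^3y^2-3cs-d/y)\,ds\,dr,
\]
which is $\mu(-1)\sT\phi(c,d)$.

By Plancherel's theorem on $Z$ and smoothness under the center of $M$, the function $\int_Z\varphi(nz)\psi(-z)\,dz$ is square-integrable on $N/Z$. So it is a Hilbert--Schmidt sum of matrix coefficients $\langle n\eta_1,\eta_2\rangle$, and $\SL_2$ acts on it by conjugation. For one such coefficient, $(\varphi_\eta)^\flat(n)\doteq\langle\eta_1,\eta\rangle\overline{\eta_2(n^{-1})}$. Hence the function $\phi$ attached to $\varphi_\eta$ lies in $L^2(F^2)$, and it transforms by a Weil representation. By \eqref{eq:cone}, $n(t)$ acts on it by $s\mapsto s+t$, so this representation is $\Omega_\psi$.
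\end{proof}

\subsection{Local results}\label{ss:localresults}
The following definition makes sense at every place and for every $B$. Let $\widetilde\bx$ lie over a point of $\cX_{c,d}$, with $c\Delta\ne0$. Its stabilizer $T=K^\times/F^\times$ acts on the fiber by a character $\chi$, and on the fiber containing $\sigma\widetilde\bx$ by $\chi^{-1}$. Give $T$ the measure defined by the basis $\sqrt\Delta$ of its Lie algebra, multiplied by $L(1,\omega_{K/F})$. Put
\[
f_{\widetilde\bx}=\int_{T\backslash H}\Phi(g^{-1}\widetilde\bx)\,gf\,dg,
\]
an element of the $(T,\chi)$-coinvariants of $\tau^B$. Fix an invariant bilinear form on $\tau^B$, and define
\[
\cI(\Phi\otimes f)(c,d)=\frac{L(1,\omega_{K/F})L(1,\tau,\Ad)}{\zeta_F(2)L(\frac12,\tau\otimes V_E)}\int_T(tf_{\widetilde\bx},f_{\sigma\widetilde\bx})\chi(t)^{-1}dt.
\]
This does not depend on $\widetilde\bx$. At unramified places we normalize so that $(f^0,f^0)=\vol H(\cO)=1$. Let $\varphi^0$ be the spherical vector with $\varphi^0(1)=1$, and let $\Delta_E$ be the discriminant of a maximal form with algebra $E$.

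\begin{prop}\label{prop:unram}
Let $F$ be nonarchimedean.
\begin{enumerate}
\item Every $\phi_{\varphi,\eta}$ lies in the image of $\cS\otimes\tau$.
\item If $6\in\cO^\times$, then $\cM(\Phi^0\otimes f^0)(c,d)\doteq\lambda_{\E(c,d)}(\varphi^0)$, and $\cI(\Phi^0\otimes f^0)(c,d)=1$ when $\E(c,d)$ is maximal.
\item We have $\cI\doteq\mu(\Delta_E/\Delta)L(\frac12,\mu\otimes V_E)^{-2}\cM^2$.
\item The function $\E\mapsto\lambda_\E(\varphi)$ has bounded support and is $O(|\Delta|^{-8})$. For $\varphi^0$ the support lies in $\X(\cO)$, and the implied constant is $O(q^4)$. For maximal $\E$,
\begin{equation}\label{eq:JR}
\lambda_\E(\varphi^0)=\frac{L(\frac12,\mu\otimes V_E)}{L(\frac32,\mu)L(1,\mu^2)L(\frac32,\mu^3)}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:arch}
Let $F=\RR$.
\begin{enumerate}
\item On $\Delta<0$ we have $\cM=0$. On $\Delta>0$ we have
\[
\cM(\Phi^0\otimes f^0)\doteq\Delta^{k-1/2},\qquad\cI\doteq\mu(\Delta)^{-1}\cM^2,\qquad\lambda_\E|_{\pi_k}\doteq\Delta^{k-1/2}\cW^\E.
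\]
\item There are irreducible subrepresentations $\cH_n\subset L^2(F^2)$, for $n\geq0$, with the following properties. Every $\SO(2)$-finite $\phi_{\varphi,\eta}$ lies in a finite sum of the $\cH_n^\infty$. The image of $\cS\otimes\tau$ contains a dense subspace of each $\cH_n^\infty$. For $\phi\in\cH_n^\infty$, the function $\sT\phi$ is supported on $\Delta\geq0$, decays rapidly as $c\to\infty$, and grows at most polynomially as $c\to0$, all continuously in $\phi$.
\end{enumerate}
\end{prop}

These are proved in \S\ref{s:unram} and \S\ref{s:arch}.

\subsection{Squares of the periods}\label{ss:squares}
We return to the global setting of the introduction, with $S\supseteq S_\tau$. Rescale each $\cM_v$ so that the first relation in Proposition \ref{prop:unram}(2) is an equality. Put $\pi^S=\bigotimes'_{v\notin S}\pi_v$. Let $\cV$ be the tensor product of $\tau^B_S$ with the space of locally constant functions on $\cX(F_S)$ with compact support in $\{c\Delta\neq0\}$.

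For $c,d\in F$ with $c\Delta\ne0$, define a functional on $\pi^S\otimes\cV$ by
\[
\ell_{c,d}(\varphi\otimes\Phi_S\otimes f_S)=\cP_{c,d}(\Phi\otimes f),
\]
where for $v\notin S$ we choose the data so that $\cM(\Phi_v\otimes f_v)(c,d)=\lambda_{\E(c,d)}(\varphi_v)$. This is well defined by multiplicity one. It vanishes unless $\Delta$ is totally positive.

For $v\notin S$ let $r_v(\E,\varphi_v)$ be $\lambda_\E(\varphi_v)^2/\mu_v(\Delta(\E))$, divided, if $v$ is finite, by the same quantity for $\varphi^0$ and a maximal form with algebra $E_v$. By \eqref{eq:equiv},
\begin{equation}\label{eq:r}
r_v(\E,m\varphi_v)=|\nu(m)|_v^3\,r_v(\E\circ m,\varphi_v).
\end{equation}

\begin{prop}\label{prop:squares}
For $\bv\in\cV$ there is $b_\bv\in C_c^\infty(F_S^2)$ such that, for factorizable $\varphi$,
\[
\ell_{c,d}(\varphi\otimes\bv)^2=b_\bv(c,d)\,L(\half,\tau\otimes V_E)\prod_{v\notin S}r_v(\E(c,d),\varphi_v).
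\]
At a point of $F_S^2$ with $c\Delta$ invertible, some $b_\bv$ is nonzero if and only if $\epsilon_v(E)$ is the Hasse invariant of $B_v$ for all $v\in S$.
\end{prop}
\begin{proof}
We may assume that there is a rational point $\bx\in\cX_{c,d}$, by the Hasse principle. Unfold $\cP_{c,d}$ once at $\bx$ and once at $\sigma\bx$. This writes $\cP_{c,d}^2$ as the product of the $\chi^{-1}$-period of $f_\bx$ and the $\chi$-period of $f_{\sigma\bx}$. By Lemma \ref{lem:chi} and Waldspurger's formula in its bilinear form \cite{W85}, \cite[Theorem 1.4]{YZZ},
\[
\cP_{c,d}(\Phi\otimes f)^2\doteq L(\half,\tau\otimes V_E)\prod_v\cI(\Phi_v\otimes f_v)(c,d).
\]
With our measures the constant does not depend on $K$ or $\chi$. For split $K$ the same identity is given by Hecke's integral. Propositions \ref{prop:unram} and \ref{prop:arch} identify the factors outside $S$. The factor at $S$ is locally constant in $(c,d)$. It can be made nonzero exactly when the coinvariants are nonzero \cite{W85}, which is the stated condition by \cite{Tu,Sa}.
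\end{proof}

\subsection{Construction of the lift}\label{ss:lift}
Assume that $S\neq\emptyset$. Let $P_1\subset P\cap Q$ be generated by $N$ and the elements $m_t=w_\beta a(t)w_\beta^{-1}$. We have $\nu(m_t)=t^3$ and $\E(c,d)\circ m_t=\E(t^2c,t^3d)$. Let $P_1(F_S)$ act on $\cV$ by
\[
n\Phi=\psi(\langle\E(c,d),n\rangle)\Phi,\qquad m_t\Phi(\bx)=|t|^6\Phi(t\cdot\bx).
\]
By \eqref{eq:equiv}, the same formulas match the action on $\varphi_v$ at the places outside $S$. So $\ell_0=\sum_{c,d}\ell_{c,d}$ is $P_1(F)$-invariant. For $\Xi$ in the unnormalized compact induction of $\cV$ to $Q(F_S)$, put
\begin{equation}\label{eq:series}
\ell(\varphi\otimes\Xi)=\sum_{\gamma\in P_1(F)\backslash Q(F)}\ell_0(\gamma\varphi\otimes\Xi(\gamma)).
\end{equation}
Each $\E$ with $\E_3\neq0$ is uniquely of the form $\E(c,d)\circ m$ with $m=x_\alpha(b)h_\beta(t)$, and these $m$ represent $P_1\backslash(P\cap Q)$.

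\begin{theorem}\label{thm:lift}
For every $\Xi$ there is a $G(\A^S)$-equivariant map $\varphi\mapsto\F$ from $\pi^S$ to cusp forms on $G$ such that $\F(gg_S)=\ell(g\varphi\otimes g_S\Xi)$ for $g\in G(\A^S)$ and $g_S\in Q(F_S)$. For $\E=\E(c,d)\circ m$ with $c\Delta\neq0$, we have
\begin{equation}\label{eq:coefficient}
\F_\E(g)=\ell_{c,d}(mg\varphi\otimes\Xi(m)).
\end{equation}
The other coefficients vanish on $G(\A^S)$.
\end{theorem}
\begin{proof}
\emph{Step 1: convergence.} First let $\varphi_\infty$ lie in the minimal $K$-type. The terms of \eqref{eq:series} are indexed by forms $\E$ with $\E_3\neq0$ and by $\gamma'\in\mathbb P^1(F)$. Represent $\gamma'$ in the $\SL_2$ of $\beta$. We can keep its finite part in a fixed compact set, and we can make all real components of its Iwasawa coordinate $h_\beta(y)$ comparable to one number $y\ll1$. The number of $\gamma'$ with $y>1/r$ is polynomial in $r$.

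By Proposition \ref{prop:unram}(4), the term vanishes unless $\E$ lies in a fixed lattice. A real cubic with real roots satisfies $|\E(i)|\asymp\|\E\|$. So Propositions \ref{prop:unram}(4), \ref{prop:arch}(1) and \ref{prop:squares}, together with \eqref{eq:r} and the convexity bound, show that the term is
\[
\ll(\|\E\|/y)^{n_0}\exp\big(-\varepsilon\,\|(\E_3/y,\E_2,y\E_1,y^2\E_0)\|\big)
\]
for some $n_0,\varepsilon>0$. This is summable because $\E_3\ne0$. Translation by $g\in G(F_\infty)$ changes $\varepsilon$ and the implied constant by powers of $\|g\|$, so the sum has moderate growth. By the Casselman--Wallach theorem, every smooth vector is obtained from $\varphi_\infty$ by a Schwartz function on $G(F_\infty)$. Thus $\ell$ converges absolutely and is continuous. It is $Q(F)$-invariant by construction.

\emph{Step 2: the Fourier--Jacobi coefficient.} Fix $\bv=\Phi_S\otimes f_S$, and let $\gamma$ be as in Theorem \ref{thm:modular}. We claim that
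\begin{equation}\label{eq:FJ}
\ell_0(w_\beta(\gamma\varphi)_{\gamma\eta}\otimes\bv)=\ell_0(w_\beta\varphi_\eta\otimes\bv)
\end{equation}
for all $\varphi\in\pi^S$ and $\eta\in\Sch((\A^S)^2)$. By continuity we may assume that $\varphi$ and $\eta$ are factorizable and $\SO(2)$-finite. By Proposition \ref{prop:FJ}, the right side depends only on the vectors $\phi_v=\phi_{\varphi_v,\eta_v}$. It has the form
\[
\sum_{c,d}p(c,d)\prod_{v\mid\infty}\sT\phi_v(c,d),
\]
where $p$ is supported on a lattice and has polynomial growth. This expression is continuous in $\phi_v\in\cH_n^\infty$. By Propositions \ref{prop:unram}(1) and \ref{prop:arch}(2), we may therefore assume that $\phi_v=\phi_{\Phi_v,f_v}$ for all $v\notin S$. The sum is then $\int_{[H]}\Theta(\Phi)f$. So \eqref{eq:FJ} follows from Proposition \ref{prop:M} and Theorem \ref{thm:modular}.

\emph{Step 3: automorphy.} Every $\Xi$ is a sum of $Q(F)$-translates of sections supported on the big cell and given there by
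\[
\Xi(w_\beta\exp(v)h_\beta(t))=\eta_S(v)1_U(t)\,\bv,\qquad v\in F_Se_0+F_Se_1,
\]
with $U\subset F_S^\times$ compact and open. So we may assume that $\Xi$ has this form. Then $\ell(\varphi\otimes\Xi)=\sum_{t\in F^\times\cap U}\Lambda(h_\beta(t)\varphi\otimes\eta_S)$, where
\[
\Lambda(\varphi\otimes\eta_S)=\sum_{v\in F^2}\eta_S(v)\,\ell_0(w_\beta\exp(v)\varphi\otimes\bv).
\]
The function $n\mapsto\Lambda(n(\varphi\otimes\eta_S))$ on $[N]$ has central character $\psi$. By unfolding, its inner product with the theta function of $\eta'_S\otimes\eta$ is $\langle\eta_S,\eta'_S\rangle\,\ell_0(w_\beta\varphi_\eta\otimes\bv)$. These theta functions span a dense subspace, and the theta functional is $\SL_2(F)$-invariant. So by \eqref{eq:FJ}, $\Lambda(\gamma\varphi\otimes\eta_S)=\Lambda(\varphi\otimes\eta_S)$ for all $\varphi$, once $\gamma\in\SL_2(F)$ is close to $1$ at $S$. As $U$ is compact, the same holds for $\ell(\cdot\otimes\Xi)$.

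Thus $g\mapsto\ell(g\varphi\otimes\Xi)$ is left invariant under the elements of $Q(F)$ and of $\SL_2(F)$ that are close to $1$ at $S$. These include $x_{-\alpha}(t)$ and $x_{-\beta}(t)$ for all $t\in F$ that are small at $S$. Taking commutators, and inducting downward on the height, we get the same for every negative root. By the big cell decomposition, the function is invariant under $G(F)\cap K_S$ for some open subgroup $K_S\subset G(F_S)$. Since $G(F)K_S=G(F_S)$, it extends to an automorphic form $\F$. The formula for $\F(gg_S)$ follows by weak approximation in $Q$. The terms of \eqref{eq:series} with $\gamma\notin P$ transform under nontrivial characters of $Z$, which gives \eqref{eq:coefficient}.

\emph{Step 4: cuspidality.} In the $7$-dimensional representation, the Hecke eigenvalues of $\F$ are those of $\Sym^2\tau\boxplus\tau|\cdot|^{1/2}\boxplus\tau|\cdot|^{-1/2}$. Since $\tau$ is cuspidal, the Jacquet--Shalika theorem shows that the constant term of $\F$ along the Borel subgroup vanishes. So its constant terms along $P$ and $Q$ are cuspidal on $\GL_2$.

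Take a finite $v\notin S$. By the geometric lemma, the real parts of the exponents of $I(\mu_v)$ are $-\alpha/2$, $-(\alpha+\beta)/2$ and $-(2\alpha+\beta)/2$. These are strictly negative on the centers of both Levi subgroups, except for $-\alpha/2$ on the center of $M$. That exponent comes from one-dimensional subquotients of the Jacquet module along $N$, which cannot be components of cusp forms. Hence $\F$ is square-integrable, by Langlands' criterion. As $\pi_k$ is tempered, $\F$ is cuspidal by \cite{Wa}.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}
Let $\varphi^0\in\pi^S$ be spherical at the finite places and lie in the minimal $K$-type at the real places.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Theorem \ref{thm:lift} to $\varphi^0$ and any $\Xi$ with $\Xi(1)=\Phi_S\otimes f_S$. By \eqref{eq:coefficient} and Propositions \ref{prop:unram}(2) and \ref{prop:arch}(1), we get $a_{\E(c,d)}(\F)\doteq\cP_{c,d}(\Phi\otimes f)$. Now rescale $\F$.
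\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $S=S_\tau$, and let $B$ be ramified exactly where $\epsilon_v=-1$.

Suppose first that $S\neq\emptyset$, and let $\F$ come from $\varphi^0$ and some $\Xi$. Its coefficients vanish unless $\E$ is integral outside $S$. If $\E$ is totally real and maximal outside $S$, then \eqref{eq:r}, \eqref{eq:coefficient} and Proposition \ref{prop:squares} give
\begin{equation}\label{eq:final}
a_\E(\F)^2=b(\E)\,L(\half,\tau\otimes V_E)\prod_{v\mid\infty}\Delta(\E)_v^{k_v-1/2}.
\end{equation}
Here $b(\E(c,d)\circ m)\doteq|\nu(m)|_S^{-3}b_{\Xi(m)}(c,d)$ defines a function $b\in C_c^\infty(\X(F_S))$.

Let $\Sigma\subset\X(F_S)$ be the compact open set of maximal forms with signs $\epsilon$. Each point of $\Sigma$ has an $\SL_2(\mathbb Z)$-translate of the form $\E(c,d)\circ m$ with $c$ invertible. So, by choosing $\Xi$ and translating $\F$ at $S$ by an element of $\SL_2(\mathbb Z)$, we can make $b$ a nonzero constant near that point. A linear combination of $N(F_S)$-translates of $\F$ multiplies $a_\E(\F)$ by any prescribed locally constant function on $\X(F_S)$. We can therefore partition $\Sigma$ into finitely many open sets, and find for each of them a lift whose coefficients are supported on it and satisfy \eqref{eq:final} there with $b=1$. Their sum is $\F^\epsilon$.

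Now suppose that $S=\emptyset$. The functionals $\ell_{c,d}$ are then defined on $\pi=\bigotimes'_v\pi_v$, and Proposition \ref{prop:squares} holds with a nonzero constant $b$. If they all vanish, take $\F^\epsilon=0$. Otherwise we use auxiliary places. For finite $v$, the representation $\pi_v$ is irreducible \cite{Mu}, and $\lambda_\E$ spans its $(N,\psi\circ\E)$-equivariant functionals \cite{JR}.

Call $\varphi_v$ \emph{special} if, for some $\Xi_v$, we have $\lambda_{\E(c,d)}(g\varphi_v)=\cM(\Xi_v(g))(c,d)$ for all $g\in Q(F_v)$ and all $c,d$. For given $\E=\E(c,d)$ with $c\Delta\neq0$, there is a special vector with $\lambda_\E\ne0$. To get one, average any vector with $\lambda_\E\neq0$ against $(\psi\circ\E)^{-1}$ over a large compact open subgroup of $N$, and then over a much larger one of $Z$. This confines $(c,d)$ and the coset $P_1g$ to small compact sets.

Choose finite places $v\ne v'$ and a vector $\varphi$, special at both, with some $\ell_{c,d}(\varphi)\neq0$. Theorem \ref{thm:lift} for $\{v\}$ and for $\{v'\}$ gives the same nonzero form, since the two series coincide. So this form generates a copy of $\pi$, and we get a cuspidal embedding $j$ of $\pi$. By irreducibility, $j$ is given by the series on all vectors with the component $\varphi_v$ at $v$. Applying irreducibility again, it is given by the series on all vectors that are special at $v'$. By uniqueness at $v'$, the $\E(c,d)$-th coefficient of $j$ is $\ell_{c,d}$ on all of $\pi$. Hence $j(\varphi^0)$ satisfies \eqref{eq:final} with constant $b\neq0$, first for the forms $\E(c,d)\circ m$, and then for all maximal $\E$ by $\SL_2(\mathbb Z)$-invariance.
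\end{proof}

\section{Unramified vectors and integrals}\label{s:unram}
Here $F$ is nonarchimedean, $B=\mathrm M_2$, and $\psi$ has conductor $0$. We define $\Phi^0$ in \S\ref{ss:basic}, and we prove Proposition \ref{prop:unram} in \S\S\ref{ss:module}--\ref{ss:maximal}.

\subsection{The basic function}\label{ss:basic}
Assume that $6\in\cO^\times$. Let $\mathcal K\subset\cG$ be the lift of $\SO(W)(\cO)$. There is a unique $\mathcal K$-invariant function $\Psi$, supported on primitive $X\in W(\cO)$, with $\Psi(\bs(\bx))=1$ when $A$ is a unit. It is the restriction of the genuine bi-invariant function on the double coset of the cube $\diag(c,1)^3$; see \cite{KP}. Define
\begin{equation}\label{eq:basic}
\Phi^0(\bx)=\sum_{n\geq0}q^{2n}\Psi(\varpi^{-n}\cdot\bx).
\end{equation}

\begin{prop}\label{prop:basic}
The function $\Phi^0$ lies in $\cS$ and is fixed by $\SL_2(\cO)$. For units $\xi$, its transform $\phi_\xi$ is $1_{\cO^2}$.
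\end{prop}
\begin{proof}
A $\mathcal K$-invariant function is supported on the points $t\cdot\bx'$ with $X'$ primitive. Indeed, we may move any point to $z=0$. Its stabilizer then contains $\diag(e,1)$ for units $e$ of norm $1$, acting by $(e,C/A)^{\pm1}$. This forces $3\mid v(C/A)$, and hence $3\mid v(A)$ and $3\mid v(C)$. We claim that, for primitive $X'$,
\begin{equation}\label{eq:count}
\cR\Psi(\bx',u)=(1_\cO(u)-q^{-3}1_\p(u))\Psi(\bx').
\end{equation}
We may take $(A',z',C')=(1,0,-c'^3)$. The equations defining $\cR\Psi$ become
\[
C=Ac'^3-u^3+3cc'u,\qquad\Nm z=N_R(c-u\theta+c'\theta^2),\qquad\theta^3=A.
\]
There are no integral solutions unless $u\in\cO$, so assume this.

Let $A$ be a unit, and let $i$ be the valuation of $N_R(c-u\theta+c'\theta^2)$. We integrate $\kappa=(z,A)$ over $z$ and then over $c$.
\begin{itemize}
\item If $F'$ is a field, then $A$ is a cube. The first integral is $1+q^{-1}$ for even $i$ and $0$ for odd $i$, and the second is $1$.
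\item If $F'$ is split and $A$ is a cube, the first integral is $(1-q^{-1})(i+1)$, and the second is $1+2q^{-1}$.
\item If $F'$ is split and $A$ is not a cube, then $3\mid i$, and both integrals are $1-q^{-1}$.
\end{itemize}
So the units $A$ contribute $1-q^{-1}$ in all cases.

Let $A\in\p$. Then $X$ and $X'$ are independent modulo $\p$. As $q\geq5$, an element of $\mathcal K$ moves them so that $A,A'$ are units and $\zeta$ is primitive. By \eqref{eq:normzeta}, $\Nm\zeta$ is then a norm from an unramified algebra $R$, so $(\zeta,A/A')=1$. Hence the integrand is $1$. Modulo $\p$, the equation $\Nm z=c^3$ has $q^2-1$ nonzero solutions, and the zero solution gives a primitive $X$ exactly when $u$ is a unit. All these points are smooth, so each contributes $q^{-3}$. This proves \eqref{eq:count}.

Put $\mathsf a=\omega(\varpi)a(\varpi)$. By \eqref{eq:basic}, \eqref{eq:kernel} and \eqref{eq:count},
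\[
\Psi=(1-q^{-2}\mathsf a^{-1})\Phi^0,\qquad w\Psi=(1-q^{-2}\mathsf a)\Phi^0.
\]
Applying $w$ to the first identity and comparing gives $w\Phi^0=\Phi^0$. So $\Phi^0$ is $\SL_2(\cO)$-fixed, and $\Psi\in\cD$ is smooth. Moreover $(1-q^{-4})\Phi^0=\Psi+q^{-2}\mathsf a^{-1}w\Psi$ lies in $\cS$.

For a unit $\xi$, the function $\phi_\xi$ is $\SL_2(\cO)$-fixed and supported on $A\in\cO$. So it is fixed by the self-dual lattice of the Heisenberg group, and it is a multiple of $1_{\cO^2}$. Evaluating at $A=1$ shows that the multiple is $1$.
\end{proof}

\subsection{The Fourier--Jacobi module}\label{ss:module}
We allow any residue characteristic again. Let $\mathcal J$ be the space of smooth $\phi\in L^2(F^2)$ such that, for each $h\in\SL_2$, the function
\[
\mu(y)|y|^{3/2}\psi(s^3y^2)(h\phi)(sy,y)
\]
is independent of $y$ for large $|y|$. Call it $g_{h\phi}(s)$. By \eqref{eq:T}, this condition holds if $\sT(h\phi)$ has bounded support in $d$. So $\mathcal J$ contains all $\phi_{\Phi,f}$ and all $\phi_{\varphi,\eta}$.

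\begin{lemma}\label{lem:J}
The quotient $\mathcal J/\Sch(F^2)$ embeds in an irreducible principal series of $\SL_2$.
\end{lemma}
\begin{proof}
We have $g_{n(t)\phi}(s)=g_\phi(s+t)$, so $g_\phi$ is locally constant. The constant $g_\phi(0)$ is the limit of the distributions $\mu(y_0)|y_0|^{3/2}\phi(x,y+y_0)$ as $y_0\to\infty$. Lower unipotents commute with translation in $y$ and fix constants, so they preserve $g_\phi(0)$. The element $a(t)$ multiplies it by $\omega(t)\mu(t)^{-3}|t|^{-5/2}$. Thus $h\mapsto g_{h\phi}(0)$ lies in the principal series with parameter $\omega\mu^3|\cdot|^{3/2}$, which is irreducible. If $g_\phi=0$, then $\phi$ has bounded support in $y$, so it is Schwartz as in the proof of Lemma \ref{lem:schwartz}.
\end{proof}

We now prove Proposition \ref{prop:unram}(1). Let $\phi\in C_c^\infty(F\times F^\times)$. Define $\Phi$ by $\phi_\xi=\phi$ for $\xi$ close to $1$, and $\phi_\xi=0$ otherwise. Then $\Phi\in\cD$ is smooth, and \eqref{eq:mellin} is a nonzero multiple of $\phi$. Taking $f$ with small support shows that $\phi$ lies in the image of $\cS\otimes\tau$.

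These $\phi$ generate $\Sch(F^2)$. Indeed, a distribution killing all their translates is supported on $y=0$, as is its Fourier transform, so it is zero. The image also contains a vector with $g_\phi\ne0$, because $\cM(\Phi\otimes f)$ can be any test function on $\{c\Delta\neq0\}$. By Lemma \ref{lem:J}, the image is all of $\mathcal J$.

\begin{lemma}\label{lem:spherical}
If $6\in\cO^\times$, the functions $\cM(\Phi^0\otimes f^0)(c,d)$ and $\lambda_{\E(c,d)}(\varphi^0)$ are linearly dependent.
\end{lemma}
\begin{proof}
Both have the form $\sT\phi$ with $\phi\in\mathcal J$ fixed by $\SL_2(\cO)$, and both are supported on $d\in\cO$. By Lemma \ref{lem:J}, some nontrivial combination $\phi$ has $g_\phi=0$. It is then supported on $y\in\p$. Since $w\phi=\phi$, it is also invariant under translation of $y$ by $\p^{-1}$. So $\phi=0$.
\end{proof}

\subsection{Toric integrals}\label{ss:tate}
Write $\Delta=t^2\Delta_E$. Scaling $X-d/2$ identifies $\cX_{c,d}$ with the binary quadratic forms of discriminant $\Delta_E$. By the conductor--discriminant formula, $\Delta_E$ is the discriminant of the order $\cO_\chi\subset K$ with the same conductor as $\chi$. The primitive forms make up one $H(\cO)$-orbit, with stabilizer $T_1=\cO_\chi^\times/\cO^\times$, and $\chi$ is trivial on $T_1$. So they support an $H(\cO)$-invariant function $\Phi_1$ that equals $1$ on $\bs(\bx)$ whenever the leading coefficient is a unit. We compute at such a point, noting that $\sigma\bs(\bx)=\bs(\sigma\bx)$.

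Write $f^0$ as a Godement section. Then
\[
J(\mu):=\frac1{\vol T_1}\int_Tf^0(t')\chi(t')^{-1}dt'=\frac{L(\frac12,\mu\otimes V_E)}{L(1,\mu^2)},
\]
since the numerator is Tate's integral of $1_{\cO_\chi}$. If $\chi$ is ramified, only the units contribute to it.

Let $e$ be the number of points of the special fiber of $T_1$. The $T_1$-orbit of the base point has measure $e/(q+1)$ in $\mathbb P^1$, and the primitive forms have measure $(q^2-1)/qe$. Hence
\[
\cM(\Phi_1\otimes f^0)\doteq\mu(t)|t|^{1/2}J(\mu).
\]
Computing the invariant pairing on the open $T$-orbit in $\mathbb P^1$ gives
\[
\int_T(t'f^0,f^0)\chi(t')^{-1}dt'=\frac{e\vol T_1}{q+1}J(\mu)J(\mu^{-1}).
\]
Finally $f_{\widetilde\bx}=f^0/\vol T_1$ and $\vol T_1\doteq L(1,\omega_{K/F})\,e/q|t|$. So $\cI(\Phi_1\otimes f^0)\doteq|t|$, with equality if $6\in\cO^\times$. By multiplicity one, this proves Proposition \ref{prop:unram}(3).

Suppose that $6\in\cO^\times$ and that $\E(c,d)$ is maximal. Then $\Phi^0=\Phi_1$ on $\cX_{c,d}$. Indeed, imprimitive integral forms occur only if $v(\Delta)=2$. In that case $v(d)=1$, so $X$ is $\varpi$ times a primitive vector, and $\Phi^0$ vanishes there.

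\subsection{Jacquet integrals at maximal orders}\label{ss:maximal}
Smoothness under $N$ bounds the support of $\lambda_\E(\varphi)$. By Hensel's lemma, this function is constant on $\E+\varpi^n\Delta^2\X(\cO)$ for some $n$, with $n=1$ for $\varphi^0$. So $\lambda_\E(\varphi)$ is an integral of the bounded function $\varphi_Z$ over the dual lattice. This gives the estimates in Proposition \ref{prop:unram}(4). For $\mu=|\cdot|^s$ and integral $\E$, it also shows that $\lambda_\E(\varphi^0)$ is holomorphic on $\operatorname{Re}s>-\frac12$, is bounded on $\operatorname{Re}s\geq0$, and tends to $1$ as $s\to\infty$. It remains to prove \eqref{eq:JR}, which by Lemma \ref{lem:spherical} and \S\ref{ss:tate} also completes part (2).

\emph{The split form.} Let $\E=t^2+t$ and $s'=s+\frac32$, with $\operatorname{Re}s$ large. Put
\[
\varphi^\sharp(g)=\int\varphi^0(\exp(v_2e_2+v_3e_3+ze_Z)g)\psi(-v_2)\,dv_3\,dv_2\,dz.
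\]
Since $\varphi^0(g)=\|\Ad(g^{-1})e_-\|^{-s'}$, the integrand at $g=1$ is
\[
\max(1,|v_2|^2,|v_3|,|z|^2,|zv_3\pm v_2^3|)^{-s'}\psi(-v_2).
\]
If $|z|>1$, the $v_3$-integral of the first factor depends only on $\max(|v_2|,|z|)$, so the $v_2$-integral vanishes. If $|z|\leq1$, the maximum is $\max(1,|v_3|,|v_2|^3)$. Therefore
\[
\varphi^\sharp(1)=\frac{\zeta_F(s'-1)}{\zeta_F(s')\zeta_F(3s'-3)}.
\]
The function $\varphi^\sharp$ is left invariant under $x_\alpha$ and $x_{-\beta}$. Comparing this with right invariance under $x_{-\beta}(\cO)$ shows that $\varphi^\sharp(\exp ve_1)=1_\cO(v)\varphi^\sharp(1)$. For $|r|>1$, the Iwasawa decomposition of $x_\beta(r)$ then gives
\[
\varphi^\sharp(\exp(ve_1)x_\beta(r))=\psi(\pm v^2/r)|r|^{-s'}1_\cO(v/r)\varphi^\sharp(1).
\]
Hence
\[
\lambda_\E(\varphi^0)=\varphi^\sharp(1)\int_F\max(1,|r|)^{1-s'}\int_\cO\psi(r(\pm x^2-x))\,dx\,dr=\varphi^\sharp(1)(1+q^{1-s'}),
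\]
which is \eqref{eq:JR}.

\emph{Residue characteristic at least $5$.} Every maximal form is $M(\cO)$-equivalent to some $\E(c,d)$ with $c\neq0$. By Lemma \ref{lem:spherical} and \S\ref{ss:tate}, the ratio $\lambda_\E(\varphi^0)/J(\mu)$ does not depend on the maximal form $\E$. So \eqref{eq:JR} follows from the split case, for unitary $\mu$ and then for all $s$.

\emph{Residue characteristic $2$ or $3$.} Let $\rho_v(s)$ be the ratio of the two sides of \eqref{eq:JR} at a place $v$ of our number field. Choose a totally real irreducible $\E$ which has the given algebra at $v$ and is split at the other places dividing $6$. Choose $m\in M(\A)$ such that $\E\circ m$ is a fixed form at infinity and is maximal at all finite places, after scaling by the conductor of $\psi$.

As $\E$ is irreducible, only the big cell contributes to the $\E$-th coefficient of the spherical Eisenstein series for $I(|\cdot|^s)$. By \eqref{eq:equiv} and the previous cases, this coefficient at $m$ equals
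\[
A(s)\,|\mathrm N_{F/\Q}\Delta_E|^{s/2-3/4}L(s+\half,V_E)\,\rho_v(s).
\]
Here $A(s)$ does not depend on $E$, and it is not identically zero for a suitable choice at infinity. The functional equations of the Eisenstein series and of $L(s,V_E)$ show that $\rho_v(s)/\rho_v(-s)$ does not depend on $E$. Taking $E_v$ split shows that this ratio is $1$. So $\rho_v$ is entire and bounded, with limit $1$ as $s\to\infty$. Hence $\rho_v=1$. \qed

\section{Archimedean vectors and integrals}\label{s:arch}
Let $F=\RR$, and rescale so that $\psi(x)=e^{ix}$. We prove Proposition \ref{prop:arch}, starting with the toric side in \S\ref{ss:realvector} and turning to the spaces $\cH_n$ in \S\ref{ss:gegenbauer}.

\subsection{The basic function}\label{ss:realvector}
Write $z=d/2+\jmath b$, and put $p_X(t)=At^2+2bt+C/3$. This polynomial has discriminant $\Delta/81$, and $|p_X(i)|^2=(A+C/3)^2+\Delta/81$. Fix $\vartheta\in C_c^\infty(\RR)$ with integral $1$, and define
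\begin{equation}\label{eq:basicreal}
\Phi^0(\bx)=p_X(i)^k\,\vartheta(A+C/3).
\end{equation}
Its support is compact over any compact set of values of $c$. Let $f^0\in\tau$ be the vector that equals $(t-i)^{-2k}$ on the big cell. Then
\[
\cM(\Phi\otimes f^0)\doteq\int_{\cX_{c,d}}\Phi(\bx)\int_\RR\sgn(p_X(t))\,p_X(t)^{k-1}(t-i)^{-2k}\,dt\,d\bx.
\]
Without the sign, the inner integral vanishes by Cauchy's theorem. So it is zero if $\Delta<0$. If $\Delta>0$, it reduces to a beta integral between the roots of $p_X$, which is $\doteq\Delta^{k-1/2}p_X(i)^{-k}$. The measure on $\cX_{c,d}$ is $\doteq d(A+C/3)\,d\arg p_X(i)$. Hence $\cM(\Phi^0\otimes f^0)\doteq\Delta^{k-1/2}$.

Next, transport a function from one fiber to another by scaling $X-d/2$ by $t>0$. This multiplies $\Delta$ by $t^2$, $\cM$ by $t^k$, and $\cI$ by $t$. So $\cI\doteq\mu(\Delta)^{-1}\cM^2$.

\subsection{The Fourier--Jacobi module}\label{ss:gegenbauer}
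For $\phi\in L^2(\RR^2)$, put
\[
\widetilde\phi(c,y)=|y|\int\phi(sy,y)\psi(s^3y^2-3cs)\,ds\ \in\ L^2(dc\,dy/|y|).
\]
By \eqref{eq:lie}, the Casimir operator acts on $\widetilde\phi$ by
\[
9\big((y\partial_y)^2+4c^3/y^2\big).
\]
It is normalized here to have eigenvalue $(l-1)^2$ on a discrete series of weight $l$.

Let $\cH_n$ be the subrepresentation on which the Casimir operator is $9(n+k)^2$ and $\widetilde\phi$ has parity $(-1)^{n+k}$ in $y$. The second condition fixes the central character. Bessel's equation has no square-integrable solution for $c<0$, and has only one of this parity for $c>0$. So every element of $\cH_n$ has the form
\[
\widetilde\phi=\alpha_1(c)J_{n+k}(2c^{3/2}/y),\qquad c>0.
\]
Let $C_n^{(k)}$ be the Gegenbauer polynomial, and put $G_n(x)=C_n^{(k)}(x)(1-x^2)_+^{k-1/2}$. The Fourier transform of $G_n$ is $\doteq r^{-k}J_{n+k}(r)$. So by \eqref{eq:T}, the form above is equivalent to
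\begin{equation}\label{eq:Gn}
\sT\phi=\alpha(c)\,G_n(d/2c^{3/2}),
\end{equation}
where $\alpha/\alpha_1$ is a constant times a power of $c$.

Conversely, let $\alpha\in C_c^\infty(\RR_{>0})$. By \S\ref{ss:realvector}, the function \eqref{eq:Gn} is $\cM(\Phi\otimes f^0)$, where $\Phi\in C_c^\infty(\cX^\circ)$ is $\Phi^0$ times a function of $(c,d)$. So it comes from a smooth vector, which solves Bessel's equation and therefore lies in $\cH_n$. Thus $\cH_n\cong L^2(\RR_{>0})$ is irreducible under the Borel subgroup, and it is a discrete series of extreme weight $\pm(3(n+k)+1)$. The image of $\cS\otimes\tau$ meets $\cH_n^\infty$ in a nonzero invariant subspace, which must be dense. The bounds for $\sT\phi$ are the usual ones in the Kirillov model.

Now let $\phi=\phi_{\varphi,\eta}$ with $\varphi\in\pi_k$. Since $\lambda_\E$ vanishes on $\pi_k$ for $\Delta<0$, the distribution $\sT\phi$ is supported on $d^2\leq4c^3$. By \eqref{eq:T}, $\|\phi\|^2$ is a constant times the integral over $c$ of the squared homogeneous Sobolev norm of order $k-\frac12$ in $d$. So for almost all $c$, $\sT\phi(c,\cdot)$ is a function in $H^{k-1/2}$.

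The $G_n$ span a dense subspace of the functions in $H^{k-1/2}$ supported on $[-1,1]$. Indeed, $C_c^\infty(-1,1)$ is dense there, and the quotient of a test function by $(1-x^2)^{k-1/2}$ is a $C^\infty$-limit of polynomials. Hence $\phi$ lies in the Hilbert sum of the $\cH_n$. Their extreme weights tend to infinity, so an $\SO(2)$-finite $\phi$ lies in a finite sum. This proves part (2).

Finally, uniqueness and \eqref{eq:equiv} show that $\lambda_\E|_{\pi_k}$ is a constant times $\Delta^{k-1/2}\cW^\E$. Suppose that the constant is zero. Then each function $\sT\phi_{\varphi,\eta}$ is supported on the null set $\Delta=0$, so $\phi_{\varphi,\eta}=0$. By the proof of Proposition \ref{prop:FJ}, applied to all $M$-translates of $\varphi$, the Fourier transform of $\varphi|_N$ along $Z$ vanishes at every nonzero frequency. This forces $\varphi=0$ for all $\varphi\in\pi_k$, which is absurd. Part (1) follows. \qed

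\begin{thebibliography}{99}
\bibitem{BHLS} P. Baki\'c, A. Horawa, S. D. Li-Huerta, and N. Sweeting, \emph{Gross's conjecture: the dihedral case}, arXiv preprint (2025).
\bibitem{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.
\bibitem{DI} W. Duke and H. Iwaniec, \emph{A relation between cubic exponential and Kloosterman sums}, Contemp. Math. \textbf{143} (1993).
\bibitem{Fl} Y. Flicker, \emph{Automorphic forms on covering groups of $\GL(2)$}, Invent. Math. \textbf{57} (1980).
\bibitem{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995).
\bibitem{FQ} A. Fr\"ohlich and J. Queyrut, \emph{On the functional equation of the Artin $L$-function for characters of real representations}, Invent. Math. \textbf{20} (1973).
\bibitem{GGS} W. T. Gan, B. Gross, and G. Savin, \emph{Fourier coefficients of modular forms on $G_2$}, Duke Math. J. \textbf{115} (2002).
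\bibitem{GG} W. T. Gan and N. Gurevich, \emph{CAP representations of $G_2$ and the spin $L$-function of $\mathrm{PGSp}_6$}, Israel J. Math. \textbf{170} (2009).
\bibitem{GRS} D. Ginzburg, S. Rallis, and D. Soudry, \emph{Cubic correspondences arising from $G_2$}, Amer. J. Math. \textbf{119} (1997).
\bibitem{JR} D. Jiang and S. Rallis, \emph{Fourier coefficients of Eisenstein series of the exceptional group of type $G_2$}, Pacific J. Math. \textbf{181} (1997).
\bibitem{Ka} D. Kazhdan, \emph{The minimal representation of $D_4$}, Progr. Math. \textbf{92}, Birkh\"auser, 1990.
\bibitem{KP} D. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES \textbf{59} (1984).
\bibitem{KY} H. H. Kim and T. Yamauchi, \emph{On the Fourier expansion of Gan--Gurevich lifts on the exceptional group of type $G_2$}, arXiv:2411.16953.
\bibitem{Li} C. Li, \emph{Fourier coefficients of automorphic forms on $G_2$ and central values of twisted $L$-functions}, unpublished note, 2015.
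\bibitem{MR} Z. Mao and S. Rallis, \emph{On a cubic lifting}, Israel J. Math. (1999).
\bibitem{Ma} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{2} (1969).
\bibitem{Mu} G. Mui\'c, \emph{The unitary dual of $p$-adic $G_2$}, Duke Math. J. \textbf{90} (1997).
\bibitem{P1} A. Pollack, \emph{The Fourier expansion of modular forms on quaternionic exceptional groups}, Duke Math. J. \textbf{169} (2020).
\bibitem{P2} A. Pollack, \emph{Exceptional theta functions and arithmeticity of modular forms on $G_2$}, arXiv:2211.05280.
\bibitem{Sa} H. Saito, \emph{On Tunnell's formula for characters of $\GL(2)$}, Compositio Math. \textbf{85} (1993).
\bibitem{Sh} T. Shintani, \emph{On construction of holomorphic cusp forms of half integral weight}, Nagoya Math. J. \textbf{58} (1975).
\bibitem{Tu} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\GL(2)$}, Amer. J. Math. \textbf{105} (1983).
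\bibitem{W81} J.-L. Waldspurger, \emph{Sur les coefficients de Fourier des formes modulaires de poids demi-entier}, J. Math. Pures Appl. \textbf{60} (1981).
\bibitem{W85} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985).
\bibitem{Wa} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.
\bibitem{Xi} W. Xiong, \emph{On certain Fourier coefficients of Eisenstein series on $G_2$}, Pacific J. Math. \textbf{289} (2017).
\bibitem{YZZ} X. Yuan, S.-W. Zhang, and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. \textbf{184}, 2013.
\end{thebibliography}
\end{document}
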